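\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}

\title[Adjacent vertex distinguishing total colourings]{The adjacent vertex
distinguishing total colouring conjecture for large maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A total colouring of a graph is \emph{adjacent vertex distinguishing} if the
endpoints of every edge have different palettes, where the palette of a vertex
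consists of its own colour and those of its edges. Coker and Johannson (2012)
found such colourings with $\Delta+C$ colours in graphs of maximum degree
$\Delta$, for a very large constant $C$. We prove that $\Delta+3$ colours suffice
once $\Delta$ is large enough. This is best possible, and it settles the
conjecture of Zhang, Chen, Li, Yao, Lu, and Wang (2005) for large maximum degree.
\end{abstract}

\maketitle

\section{Introduction}

All graphs are finite, and they are simple unless we call them multigraphs.
The degree of $v$ in $G$ is $d_G(v)$, and logarithms are natural.

A \emph{total colouring} of $G$ assigns colours to its vertices and edges so that
any two adjacent or incident elements get different colours. The \emph{palette}
of a vertex $v$ is the set of colours used on $v$ and on the edges at $v$. A total
colouring is \emph{adjacent vertex distinguishing}, or an \emph{AVD-total
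colouring}, if adjacent vertices always have different palettes. Only neighbours
of equal degree can violate this condition. Zhang, Chen, Li, Yao, Lu, and
Wang~\cite{Z05} introduced these colourings and proposed the following bound.

\begin{conjecture}[\cite{Z05}]\label{conj}
Every graph with maximum degree $\Delta$ has an AVD-total colouring with
$\Delta+3$ colours.
\end{conjecture}

Complete graphs of odd order at least three need this many colours~\cite{Z05}.
The conjecture has been verified for complete graphs and bipartite
graphs~\cite{Z05}, for $\Delta=3$~\cite{C08}, for $\Delta=4$~\cite{LLLM17}, for
planar graphs with $\Delta\geq 8$, and for several other classes;
see~\cite{BGS26} for a recent account. In general, $2\Delta$ colours suffice when
$\Delta\geq3$~\cite{HWY12}. Coker and Johannson~\cite{CJ12} showed that
distinguishing neighbours costs only a bounded number of colours beyond those of
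an optimal total colouring. Molloy and Reed~\cite{MR98} proved that total
colourings with $\Delta+10^{26}$ colours exist for large $\Delta$. Together these
results give a bound $\Delta+C$ with a very large $C$, which is the best general
bound we know of.

We prove Conjecture~\ref{conj} for all but finitely many values of $\Delta$.

\begin{theorem}\label{thm:main}
There is a constant $\Delta_0$ such that all graphs of maximum degree
$\Delta\geq\Delta_0$ admit an AVD-total colouring with $\Delta+3$ colours.
\end{theorem}

Our starting point is the scheme that Joret and Lochet~\cite{JL20}, building on
Hatami~\cite{H05}, used for the analogous problem on edge colourings. They begin
with a colouring from Vizing's theorem and let each vertex of large degree select
two of its edges at random, subject to a cap on the number of selections pointing
at any one vertex. The selected edges get new colours. Equality of two palettes
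pins down the selection, so it is rare, and the remaining equalities are repaired
afterwards.

Here a vertex selects one edge and takes over its old colour. (Such edges are the
`reject edges' of~\cite{McR93,MR98}.) We have only two new colours, so the cap
must be $1$, whereas the entropy compression argument of~\cite{JL20} gives $13$.
We therefore make the selections by a semi-random process with equalising coin
flips, in the style of~\cite{K96,MR02}. A cap of $1$ leaves no room for repairs,
and the main new ingredient is a gadget that creates some. It uses the colours
left missing by Vizing's theorem to colour four vertices at the price of two. We
also borrow the use of Kempe changes to balance missing colours
from~\cite{BKLS04}, the savings in sparse neighbourhoods from~\cite{MR02}, and the
sampling of short lists from~\cite{ACK19}.

Our $\Delta_0$ is enormous, and the proof says nothing about small $\Delta$. Nor
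does it reach the stronger conjecture of Pil\'sniak and Wo\'zniak~\cite{PW15}, in
which neighbours must be distinguished by the sums of their palettes.

Section~\ref{sec:initial} constructs the initial edge colouring and divides the
vertices into big and small ones. Section~\ref{sec:big} contains most of the proof
and distinguishes the big vertices. Section~\ref{sec:small} deals with the small
ones.

\section{Initial colouring}\label{sec:initial}

Fix a graph $G$ whose maximum degree $\Delta$ is sufficiently large. The letter
$K$ stands for a quantity bounded by a fixed power of $\log\Delta$, and its value
may change between occurrences. An event is \emph{very likely} if it fails with
probability $\Delta^{-\Omega(\log\Delta)}$.

We use the inequalities of Chernoff, Hoeffding and McDiarmid, and the following
form of the Local Lemma; see~\cite{MR02}. Suppose that finitely many bad events
are determined by independent variables, and that for each of them the events
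sharing a variable with it, itself included, have total probability at most $1/4$.
Then all the bad events can be avoided. Before Section~\ref{sec:small}, each event
will depend on $\Delta^{O(1)}$ variables and each variable will affect
$\Delta^{O(1)}$ events. Thus very likely statements can be made to hold
simultaneously.

Let $m:=\lceil\log\Delta\rceil$, $k:=100m^2$ and $\ell:=(m+1)k$. A vertex $v$ of
$G$ is \emph{small} if $d_G(v)\leq\Delta-\ell$, and \emph{big} otherwise. Among
the edges joining two small vertices of equal degree, choose a maximal set $J$
with at most $m$ edges at each vertex, and put $G_0:=G-J$. If $uv\in J$ meets no
other edge of $J$ and $d_G(u)\geq\Delta/3$, then $u$ and $v$ are \emph{partners},
and both are called \emph{paired}.

Let $G_1$ be the multigraph obtained from $G$ by replacing each edge of $J$ with
$k$ parallel edges. Ore's refinement of Vizing's theorem~\cite{O67} states that a
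multigraph has a proper edge colouring with $\max_v(d(v)+\mu(v))$ colours, where
$\mu(v)$ is the largest multiplicity of an edge at $v$. Hence $G_1$ has a proper
edge colouring with colour set $C:=\mathbb{Z}_{\Delta+1}$. We first spread out its
missing colours.

\begin{lemma}\label{lem:spread}
There are a proper edge colouring $\psi:E(G_1)\to C$ and sets $M(v)$ of colours
missing at $v$ with the following properties. If $v$ is big then $M(v)$ contains
all colours missing at $v$, and if $v$ is small then $|M(v)|=2$. For every vertex
$v$ and colour $a$, at most $K$ neighbours $u$ of $v$ have $a\in M(u)$.
\end{lemma}

\begin{proof}
Start with any colouring and any sets $M(v)$ of the required sizes. Call the pairs
$(u,a)$ with $a\in M(u)$ \emph{holes}. Choose $h$ with
$|C|/2<2^h\leq|C|$, and identify some $2^h$ colours with $\{0,1\}^h$.

In round $i=1,\dots,h$, consider each pair of these colours differing only in
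coordinate $i$. Swap the two colours independently with probability $1/2$ on each
path component of their subgraph, including one-vertex paths. When a path is
swapped, exchange the two colours in the sets $M(u)$ at its ends as well. Each hole
with a colour in $\{0,1\}^h$ gets a uniformly random $i$-th coordinate, and each
coin affects at most two holes.

Put $n_0:=\ell\Delta$ and $n_{i}:=n_{i-1}/2+\sqrt{n_{i-1}}\log\Delta$. By
Hoeffding's inequality and the Local Lemma, we can ensure after round $i$ that
every neighbourhood contains at most $n_i$ holes whose colours have any given
first $i$ coordinates. Since $\sqrt{n_i}\leq\sqrt{n_{i-1}/2}+\log\Delta$, we have
$n_h\leq K$. Now repeat the procedure with a second set of $2^h$ colours that
includes all the remaining ones. This leaves the holes of all other colours
unchanged.
\end{proof}

The $k$ colours on the copies of an edge $e\in J$ are \emph{reserved} for $e$, and
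also \emph{reserved at} its endpoints. We will use one of them for $e$ in
Section~\ref{sec:small}.

Next we embed $G_0$ in an almost regular graph $H$. Its vertices are the triples
$(v,\pi,x)$, where $v\in V(G)$, $\pi$ is a permutation of $C$, and
$x\in\mathbb{Z}_2^C$. For each $(\pi,x)$ we take a copy of $G_0$ coloured by
$\pi\circ\psi$, and we put $M(v,\pi,x):=\pi(M(v))$. Whenever a colour
$a\notin M(v,\pi,x)$ is missing at $(v,\pi,x)$ in this copy, we add an edge of
colour $a$ to $(v,\tau_a\circ\pi,x+e_a)$. Here $e_a$ is a unit vector and
$\tau_a(b):=2a-b$. This rule is symmetric, because $\tau_a$ is an involution
fixing $a$.

Let $\ph$ be the resulting proper edge colouring of $H$. We identify $G_0$ with
the copy indexed by $(\mathrm{id},0)$ and call its vertices and edges \emph{real}.
All others are \emph{dummy}. The words big, small and paired refer only to real
vertices. From now on $N(v)$, $N^+(v)$ and $N_0(v)$ denote neighbourhoods in $H$,
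in $H\cup J$ and in $G_0$, respectively. We write $\ph_a(v)$ for the neighbour
joined to $v$ by an edge with $\ph$-colour $a$, if there is one. The following
properties hold, the last one because $a\mapsto 2a-b$ is at most two-to-one.
\begin{enumerate}[label=(H\arabic*)]
\item $G_0$ is an induced subgraph of $H$, so partners are not adjacent in $H$.
Big vertices meet no dummy edges, and each dummy vertex has at most one real
neighbour.
\item The set of colours missing at $v$ is exactly $M(v)$, and
$1\leq|M(v)|\leq\ell$.
\item For all $v$ and $a$, at most $K$ vertices $u\in N(v)$ have $a\in M(u)$.
\end{enumerate}

Finally, declare each edge $uu'$ of $H$ with $M(u)\cap M(u')=\emptyset$ to be a
\emph{link}, independently with probability $\log^2\Delta/\Delta$. By (H3),
Chernoff's inequality and the Local Lemma, we may assume the following for every
vertex $v$ and colour $a$.
\begin{enumerate}[label=(L\arabic*)]
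\item There are at most $K$ links $vu'$, and at least five of them have
$a\notin M(u')$.
\item At most $K$ links $uu'$ have $u\in N(v)$ and $a\in M(u')\cup\{\ph(uu')\}$.
\end{enumerate}

\section{Big vertices}\label{sec:big}

We call the colours in $C$ \emph{old} and add two \emph{new} colours. This section
proves the following statement.

\begin{lemma}\label{lem:big}
The graph $G_0$ has a total colouring with these $\Delta+3$ colours such that
\begin{enumerate}[label=(\roman*)]
\item the endpoints of each edge of $J$ have different colours;
\item adjacent big vertices have different palettes, and so do partners;
\item the palette of each vertex $v$ contains at most two colours reserved at $v$.
\end{enumerate}
\end{lemma}

Partners are included because the colour given later to the edge between them
cannot distinguish them. We use the parameters
\begin{gather*}
p:=\Delta^{-10^{-6}},\qquad \xi:=p^{220},\qquad \zeta:=p^{2200},\qquad
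\eta:=p^{2400},\\
\eps:=\Delta^{-0.01},\qquad T:=2\lceil\Delta^{0.1}\rceil,\qquad d:=p^2\Delta/2.
\end{gather*}

\subsection{Sides, permits and operations}

Each vertex $v$ of $H$ will be given one of the new colours as its \emph{side}
$\sigma(v)$. The other new colour is denoted $\bar\sigma(v)$. Starting from $\ph$,
we perform local operations in which $v$ takes at most one \emph{out-step} and at
most one \emph{in-step}. The out-step colours $v$, and it is the only occasion on
which $\sigma(v)$ can appear at $v$. The in-step gives the colour $\bar\sigma(v)$
to one edge at $v$. An edge is \emph{intact} until it is recoloured or deleted,
and operations only touch intact edges. The symbols $\ph$ and $M$ always refer to
the initial colouring.

We restrict in advance the old colours that a step may involve. For a big vertex
$v$, let $\cB(v)$ consist of $M(v)$ and all sets
$(M(v)\setminus\{b\})\cup\{\ph(e)\}$, where $b\in M(v)$ and $e$ is a link at $v$.
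Two vertices are \emph{rivals} if they are partners, or if they are adjacent big
vertices $u,v$ with $\cB(u)\cap\cB(v)\neq\emptyset$.

For each $v\in V(H)$ there are \emph{permits} $(v,a,\tout)$ and $(v,a,\tin)$ for
all $a\in C$, and one further permit $(v,*)$. The following pairs of permits
\emph{conflict}.
\begin{enumerate}[label=(C\arabic*)]
\item $(u,a,\tin)$ and $(v,b,\tin)$, if $u,v$ are adjacent big vertices and
$X\cup\{a\}=Y\cup\{b\}$ for some $X\in\cB(u)$ and $Y\in\cB(v)$ with $a\notin X$
and $b\notin Y$.
\item $(u,*)$ and $(v,*)$, if $u,v$ are big rivals.
\item Let $u,v$ be partners, and let $D$ be the symmetric difference of the sets
of colours on their real edges. Two permits of type $\tin$ or $\tout$ at vertices
of $\{u,v\}$ conflict if they have different vertices and the same colour. If
$|D|\leq8$, they also conflict when both their colours lie in $D$ and they differ
in vertex or in type.
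\end{enumerate}
By (H3) and (L2), a given colour lies in a member of $\cB(v)$ for at most $K$
vertices $v$ in any neighbourhood. So each vertex has at most $K$ rivals, and each
permit conflicts with at most $K$ others. We note two facts about (C1). If $a=b$,
then $u$ and $v$ are rivals. If $a\neq b$ and $u$ has an edge of colour $b$, then
that edge is a link.

We now make the following random choices. Sides are uniform and independent,
except that partners get opposite sides. Each permit is picked independently with
probability $2p$. A picked permit is \emph{granted} if no conflicting permit is
picked and an independent coin succeeds, where the coin is biased so that the
permit is granted with probability exactly $p$. Any $n\leq13$ pairwise
non-conflicting permits are then all granted with probability at least $p^n/2$.

Let $A$ be the set of vertices $v$ for which $(v,*)$ is granted. These vertices
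will not need an in-step. Put each vertex into a set $R_1$ with probability
$p^{19}$, and each vertex of $A\setminus R_1$ into a set $R_2$ with probability
$p^{14}$. The in-steps of $R:=R_1\cup R_2$ are saved for repairs. Every vertex
lies in $R$ with the same probability $\rho\leq2p^{15}$.

There are three main operations.

\smallskip\noindent\textbf{Arcs.}
An \emph{arc} of colour $a$ is a pair $(v,w)$ with $w=\ph_a(v)$ such that
$\sigma(v)\neq\sigma(w)$ and the permits $(v,a,\tout)$ and $(w,a,\tin)$ are
granted. To \emph{perform} it, give the colour $a$ to $v$ and the colour
$\sigma(v)$ to $vw$. This is an out-step of the tail $v$ and an in-step of the
head $w$.

\smallskip\noindent\textbf{Gadgets.}
A \emph{gadget} with \emph{first head} $w$ and \emph{second head} $w'$ consists of
a link $uu'$ and arcs $(u,w)$, $(t,w)$, $(u',w')$, $(t',w')$ such that
\begin{itemize}
\item the six vertices are distinct, and the four arcs have distinct colours;
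\item $\ph(tw)\in M(u)$, $\ph(t'w')\in M(u')$, $\sigma(u)=\sigma(u')$ and
$w'\in A$;
\item $(u,\ph(tw),\tout)$, $(u,\ph(uu'),\tout)$, $(u',\ph(t'w'),\tout)$ and
$(u',\ph(uu'),\tout)$ are granted.
\end{itemize}
To perform it, give each of the four tails the colour of its arc. Then recolour
$uw$ with $\ph(tw)$ and $tw$ with $\sigma(t)$, do the same on the primed vertices,
and recolour $uu'$ with $\sigma(u)$. This makes four out-steps but only two
in-steps.

We will need two bounds, which hold even if sides and permits are ignored:
\begin{equation}\label{eq:gadgets}
\parbox{0.85\textwidth}{For $z\neq w$, at most $K\Delta$ gadgets contain $z$ and
have $w$ as a head. For $a\in C$, at most $K\Delta$ gadgets have $w$ as a head and
contain an arc of colour $a$.}
\end{equation}
Indeed, by symmetry let $w$ be the unprimed head. The gadget is then determined,
up to $K$ choices, by $u\in N(w)$ and by the colour $\ph(u'w')$. By (H3), (L1) and
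(L2), prescribing any one of $u$, $t$, $u'$, $\ph(uw)$, $\ph(tw)$, $\ph(t'w')$
leaves at most $K$ choices for $u$. Prescribing one of $w'$, $t'$, $\ph(u'w')$
leaves at most $K$ gadgets for each $u$.

\smallskip\noindent\textbf{Switches.}
Let $vw$ be a real edge of colour $\alpha$. For colours $\beta,\gamma$ put
\[
x:=\ph_\beta(w),\quad x':=\ph_\alpha(x),\quad z:=\ph_\beta(v),\quad
y:=\ph_\gamma(z),\quad y':=\ph_\beta(y).
\]
These vertices are the \emph{helpers}. We call $(\beta,\gamma)$ a \emph{switch}
for $(v,\alpha)$ if
\begin{itemize}
\item the helpers exist and lie in $R_1$, and $v,w,x,x',z,y,y'$ are distinct,
except that $x'=z$ is allowed;
\item $\beta$ is not reserved at $w$, the edge $wx$ is real if $w$ is paired, and
the edge $zy$ is real if $z$ is paired;
\item $\sigma(z)\neq\sigma(v)$, $\sigma(x)=\sigma(x')$ and $\sigma(y)=\sigma(y')$;
\item the permits $(v,\beta,\tout)$, $(x,\beta,\tin)$, $(x',\alpha,\tin)$ are
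granted, and so is $(x,\alpha,\tin)$ if $x$ is paired;
\item the permits $(z,\gamma,\tin)$, $(y,\gamma,\tin)$, $(y',\beta,\tin)$ are
granted, and so is $(y,\beta,\tin)$ if $y$ is paired.
\end{itemize}
To perform it, give $v$ the colour $\alpha$ and recolour $vw$, $wx$, $vz$ with
$\beta$, $\alpha$, $\sigma(v)$, respectively. This is an out-step of $v$. If
$x'=z$, recolour $xx'$ with $\beta$; only $z$ takes an in-step. Otherwise,
recolour $xx'$, $zy$, $yy'$ with $\bar\sigma(x)$, $\beta$, $\bar\sigma(y)$,
respectively; all five helpers take an in-step. In both cases $\alpha$ disappears
from the edges at $v$, and no vertex of $H$ gains an old colour on its edges.

\smallskip
A real vertex $v$ with $|N_0(v)|\geq(1-\zeta)\Delta$ is \emph{dense} if at most
$\zeta\Delta^2$ pairs of vertices in $N_0(v)$ are non-adjacent in $G$, and
\emph{sparse} otherwise. The remaining real vertices are \emph{thin}.

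\begin{lemma}\label{lem:static}
The random choices can be made so that the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item Each vertex is the head of $d\pm2\Delta^{2/3}$ arcs, and the tail of
$(1-\rho)d\pm2\Delta^{2/3}$ arcs with head outside $R$. For all $v$ and $a$, there
are $(1-\rho)d\pm2\Delta^{2/3}$ arcs of colour $a$ with tail in $N^+(v)$ and head
outside $R$.
\item Each vertex is the first head of at least $p^{14}\Delta^2$ gadgets whose
second head is outside $R$.
\item For each real edge $vw$ there are at least $p^{104}\Delta^2$ switches for
$(v,\ph(vw))$.
\item If $v$ is sparse, there are at least $\zeta p^5\Delta^3$ triples $(u,u',a)$
such that $u,u'\in N_0(v)$ are distinct, non-adjacent in $G$, and tails of arcs of
colour $a$ with heads outside $R$. If $v$ is thin, then $(v,a,\tout)$ is granted
for at least $\zeta p^2\Delta$ colours $a$ of dummy edges at $v$.
\item Each vertex $v$ has at most $2p^{19}\Delta$ neighbours in $R_1$. It has at
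least $p^{18}\Delta$ neighbours $y\in R_2$ such that $\sigma(y)=\sigma(v)$ and both
$(v,\ph(vy),\tin)$ and $(y,\ph(vy),\tin)$ are granted.
\item Each $e\in J$ has a reserved colour, called its \emph{spare} colour, for
which no permit is granted at either endpoint of $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (S6) fails for a given edge with probability at most $(8p)^k$. For each
other quantity, condition on the side of the vertex under consideration. We then
have a sum of at most $K\Delta^i$ indicators, for some $i\leq3$. Each indicator
depends on at most $K$ independent choices, and each choice affects at most
$K\Delta^{i-1}$ indicators; for (S2) this follows from~\eqref{eq:gadgets}. By
McDiarmid's inequality the sum is very likely within $\Delta^{i-1/3}$ of its
expectation. It remains to estimate the expectations.

For (S1), the two permits of a potential arc lie in different components of the
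conflict graph. So an ordered edge is an arc with probability exactly $p^2/2$,
independently of whether its head lies in $R$. By (H2) and (H3), each count has
$\Delta\pm K$ candidates.

For (S2), fix $w$ and take any of the $\Delta-K$ or more neighbours $u$ with
$M(u)\cap M(w)=\emptyset$. Choose $b\in M(u)$ so that $t:=\ph_b(w)$ is not the
partner of $u$. This is possible as $|M(u)|=2$ when $u$ is paired. By (L1) there
is a link $uu'$ such that $\ph(uw)\notin M(u')$ and $u'$ is neither $w$, nor $t$,
nor a partner of one of them. Fix $b'\in M(u')$. For all but $K$ choices of
$w'\in N(u')$, the vertex $t':=\ph_{b'}(w')$ exists, the six vertices and the four
colours are distinct, no two of the vertices are partners, and the permits needed
at $w'$ do not conflict with those needed at $w$. Then none of the $13$ required
permits conflict, and the six sides are independent. The expectation is therefore
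$\Omega(p^{13}\Delta^2)$.

For (S3), paired vertices have at least $\Delta/3-1$ real edges. So the conditions
that involve no random choice hold for at least $\Delta/3-K$ values of $\beta$,
each with at least $\Delta/3-K$ values of $\gamma$. Discard the at most $K$ values
of $\beta$ for which $vz$ or $xx'$ is a link, or one of $x,x',z$ is the partner of
$v$. The permits in the fourth item of the definition then do not conflict. Given
$\beta$, each permit in the fifth item depends injectively on $\gamma$. Discard the
at most $K$ values of $\gamma$ for which one of them conflicts with a permit in the
fourth item, or $yy'$ is a link, or one of $y,y'$ is a rival of one of
$v,x,x',z$. By the two facts about (C1), no conflicts remain. The only possible
partners among $v$ and the helpers are $z$ and one of $x,x'$, so the conditions on
sides hold with probability $1/8$. The expectation is
$\Omega(p^8\cdot p^{95}\Delta^2)$.

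For (S4), given $u$ and $a$, all but $K$ choices of $u'$ make the ends of the two
edges of colour $a$ distinct, with no rivals between the two edges. This gives
expectation $\Omega(\zeta p^4\Delta^3)$. For thin vertices it is
$\Omega(\zeta p\Delta)$. In (S5) the first expectation is at most $p^{19}\Delta$,
and the second is $\Omega(p^{17}\Delta)$, as we see by ignoring the rivals of $v$.
\end{proof}

We fix such choices for the rest of the section.

\subsection{A randomised algorithm}

The algorithm runs in rounds $j=0,1,\dots,\lfloor(1-\eta)T\rfloor-1$. Put
\[
q_j:=1-\frac jT,\qquad s_j:=q_j-\rho\max\Bigl\{0,1-\frac{2j}T\Bigr\},\qquad
r_j:=1-\frac{q_{j+1}}{q_j},\qquad r'_j:=1-\frac{s_{j+1}}{s_j}.
\]
We omit the index $j$ when the round is understood. Note that $r=1/(Tq)$ and
$r'\leq2r$.

The algorithm keeps track of three kinds of \emph{items}: vertices, arcs, and one
\emph{slot} for each vertex, which represents its in-step. Initially all items are
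\emph{alive}, except for the slots of $R$. An arc is \emph{open} if its tail and
the slot of its head are alive. It is \emph{usable} if it is open and is itself
alive. A gadget is usable if its four arcs are.

The \emph{moves} of round $j$ are the usable arcs and, if $j<T/2$, the usable
gadgets. Two moves \emph{clash} if they colour the same vertex, have a common head,
or give the same colour to two vertices adjacent in $H\cup J$. A move \emph{hits}
the vertices it colours and the slots of its heads. It also hits each arc $(v,w)$
whose colour it gives to a vertex of $N^+(v)$, unless it already hits $v$ or the
slot of $w$. Round $j$ proceeds as follows, with $\omega:=(1-\eps)r/(dqs)$.
\begin{enumerate}[label=\arabic*.]
\item If $j<T/2$, then for each $w$ whose slot is alive, divide the weight
$2\rho/(Ts)$ equally among the usable gadgets with first head $w$.
\item Give each usable arc the weight $\omega$ minus the total weight of the
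gadgets containing it.
\item Activate each move independently, with probability equal to its weight.
Perform the active moves that clash with no other active move.
\item Kill every item hit by an active move. In addition, kill items by
independent coins, so that in total each living vertex and arc dies with
probability exactly $r$, and each living slot with probability exactly $r'$.
\end{enumerate}

We will ensure that the following invariants hold at the start of each round.
\begin{enumerate}[label=(I\arabic*)]
\item Each vertex is the tail of $(1\pm\eps/2)dqs$ living arcs whose head has a
living slot.
\item Each vertex is the head of $(1\pm\eps/2)dq^2$ living arcs with a living
tail.
\item For all $v$ and $a$, there are $(1\pm\eps/2)dqs$ open arcs of colour $a$
with tail in $N^+(v)$.
\item If $j<T/2$, each vertex with a living slot is the first head of at least
$p^{15}\Delta^2$ usable gadgets.
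\end{enumerate}

These invariants make the round well defined. By (I4), a gadget has weight at most
$8r/\Delta^2$. Since $\omega\geq r/(p^2\Delta)$, it follows
from~\eqref{eq:gadgets} that each usable arc has weight between $0.9\omega$ and
$\omega$. By (I1), the moves hitting a living vertex have total weight between
$(1-2\eps)r$ and $r$. By (I3), the moves hitting an arc have total weight at most
$r$.

For the living slot of a vertex $w$, the total is $\omega$ times the count in
(I2), minus the weight of the gadgets having $w$ as a head, because each of these
contains two arcs into $w$. The first term lies between $(1-2\eps)/(Ts)$ and
$1/(Ts)$. Also, $r'$ equals $(1-2\rho)/(Ts)$ if $j<T/2$, and $1/(Ts)$ otherwise.
So the total is at most $r'$. If $w\notin A$, then $w$ is never a second head, and
the total is at least $r'-4\eps r$. In particular, the moves clashing with a given
move have total weight $O(r)$.

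The algorithm maintains a partial total colouring of $H$ in which the ends of an
edge of $J$ never get the same colour. Indeed, once a vertex of $N^+(v)$ has colour
$a$, no arc of colour $a$ with tail $v$ is usable. A recoloured edge is either the
link of a performed gadget, with both ends coloured, or has an end that received
its $\ph$-colour. Hence the edges of a move are intact. Moves that do not clash
are edge-disjoint, and no vertex takes two out-steps or two in-steps.

Let $\cY$ consist of the sets $N(h)$ and $\ph_a(N(h))$ for $h\in V(H)$ and
$a\in C$. Let $\cQ$ consist of the sets
\[
Q_h:=\{(v,a):\ph_a(v)\in N(h)\},\qquad
Q'_h:=\{(v,a):\ph_a(v)\in N(\ph_a(h))\}
\]
for $h\in V(H)$. In each of these, every colour occurs in at most $\Delta$ pairs.

\begin{lemma}\label{lem:algorithm}
Some execution of the algorithm ends with the following properties.
\begin{enumerate}[label=(A\arabic*)]
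\item Each set in $\cY$ contains at most $3\eta\Delta$ uncoloured vertices, and at
most $3\eta\Delta$ vertices outside $A\cup R$ that have taken no in-step.
\item If $v$ is dense, then $N_0(v)$ contains at least $\eta\Delta/2$ uncoloured
vertices.
\item If $v$ is sparse, then the number of coloured vertices in $N_0(v)$ exceeds
the number of their colours by at least $\zeta p^6\Delta$.
\item Each $Q\in\cQ$ contains at most $3\eta\Delta^2$ pairs $(v,a)$ with $v$
uncoloured. For at most $10p^{110}\eta\Delta^2$ of these, $v$ is dense and no
vertex of $N_0(v)$ has colour $a$.
\end{enumerate}
\end{lemma}

We postpone the proof and first explain how such an execution yields
Lemma~\ref{lem:big}.

\subsection{Completing the colouring}

Take an execution as in Lemma~\ref{lem:algorithm}, and forget the colours of the
dummy vertices. Let $U$ be the set of uncoloured real vertices. For $v\in U$, form
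a list from
\begin{itemize}
\item the colour $\sigma(v)$ and the $\ph$-colours of the real edges at $v$,
\item the spare colour of each edge of $J$ at $v$, and
\item the colours $a$ of intact dummy edges at $v$ for which $(v,a,\tout)$ is
granted.
\end{itemize}
Let $L(v)$ be what remains after removing the colours of the neighbours of $v$ in
$G$. Each old colour in $L(v)$ lies on an intact edge at $v$. For a real edge this
holds because otherwise its other end would have that colour. For a spare colour it
holds because a move touching the edge would need a permit at $v$.

The first two items supply $d_G(v)+1$ colours, so $|L(v)|$ exceeds the degree of
$v$ in $G[U]$. That degree is at most $4\eta\Delta$ by (A1). If $v$ is dense, then
$|L(v)|\geq\eta\Delta/2$ by (A2). Otherwise $|L(v)|\geq\zeta p^6\Delta$, by (A3) or
(S4). For $Q\in\cQ$, let $\pi_Q(v)$ be the proportion of colours $a\in L(v)$ with
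$(v,a)\in Q$. Then (A4) gives
\begin{equation}\label{eq:load}
\sum_{v\in U}\pi_Q(v)\leq20p^{110}\Delta+\frac{3\eta\Delta}{\zeta p^6}
\leq p^{109}\Delta .
\end{equation}

\begin{lemma}\label{lem:lists}
There is a proper vertex colouring $f$ of $G[U]$ with $f(v)\in L(v)$ such that
each $Q\in\cQ$ contains at most $p^{108}\Delta$ of the pairs $(v,f(v))$.
\end{lemma}

\begin{proof}
Let $\tau:=\lceil\log^3\Delta\rceil$ and $B:=\lfloor\eta\Delta/\tau\rfloor$.
Distribute $U$ uniformly at random among classes $U_B,\dots,U_1$, which will be
coloured in this order. By Chernoff's inequality, \eqref{eq:load} and the Local
Lemma, we may assume the following for all $v$, $i$ and $Q$. The vertex $v$ has at
most $5\tau$ neighbours in $U_i$. It has at most $(1-\frac{i}{2B})|L(v)|$
neighbours in $U_B\cup\dots\cup U_{i+1}$. Finally,
$\sum_{v\in U_i}\pi_Q(v)\leq2p^{109}\Delta/B$.

When we reach $U_i$, each of its vertices $v$ has at least $i|L(v)|/(2B)$ available
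colours. It samples $6\tau$ of them uniformly at random, or takes all of them if
there are fewer. The expected number of sampled pairs in $Q$ is at most
$24\tau p^{109}\Delta/i$. This bound exceeds $\tau^3$, and each vertex contributes
at most $6\tau$ pairs. So we can ensure that every $Q$ gets at most twice the
bound. Each sample is larger than the degree of its vertex in $G[U_i]$, and we
colour $U_i$ greedily from the samples. Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:big}]
We first give each $v\in U$ the colour $f(v)$, which is its out-step. If
$f(v)=\sigma(v)$, no edge needs to change. If $f(v)$ lies on a dummy edge at $v$,
we delete this edge. Otherwise $f(v)$ lies on a real edge at $v$, which we call
\emph{pending}, and we need a switch for $(v,f(v))$.

Among the switches given by (S3), keep those with no helper in $U$ whose five edges
$wx$, $xx'$, $vz$, $zy$, $yy'$ are intact and not pending. By (A1), the first
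condition removes $O(\eta\Delta^2)$ switches. The second then removes at most
$K\Delta$. Indeed, every pending or deleted edge was chosen by one of its ends in
$U$, and the algorithm recoloured at most four edges at each vertex. Moreover, the
algorithm can recolour an edge inside $R_1$ only if it is a link, so (L2) deals
with $xx'$ and $yy'$. At least $p^{104}\Delta^2/2$ switches remain for each pending
edge.

Fix a vertex $h$, and count the switches, over all pending edges, that have $h$ as
a helper. If $h=x$ then $(v,f(v))\in Q_h$, and if $h=x'$ then $(v,f(v))\in Q'_h$.
In both cases $v$ determines $\beta$, so there are $O(p^{108}\Delta^2)$ such
switches. If $h=z$, then $v\in N(h)$, and $v$ determines $\beta$. If $h=y$, the
switch is determined by $z\in N(h)$ and $v\in N(z)$. If $h=y'$, it is determined by
$\beta$ and $v\in\ph_\beta(N(\ph_\beta(h)))$. As $v\in U$, each of the last three
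cases gives $O(\eta\Delta^2)$ switches by (A1).

Call switches for different pending edges \emph{incompatible} if they share a
helper or one of their five edges. Each of these edges has a helper as an
endpoint, so a switch is incompatible with $O(p^{108}\Delta^2)$ others. Haxell's
theorem~\cite{Hax01} states that if the vertices of a graph of maximum degree
$D\geq1$ are partitioned into classes of size at least $2D$, then some independent
set meets every class. Hence we can choose pairwise compatible switches, one for
each pending edge. We perform them all.

Next, let $W$ be the set of big vertices outside $A$ that have taken no in-step. By
(A1) and (S5), every vertex has at most $3p^{19}\Delta$ neighbours in $W$. A vertex
$v\in W$ meets $O(\eta\Delta)$ edges that are not intact. So at least
$p^{18}\Delta/2$ of the neighbours $y\in R_2$ given by (S5) are joined to $v$ by
intact edges. By Hall's theorem we can choose distinct such neighbours for all
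$v\in W$. We recolour each chosen edge $vy$ with $\bar\sigma(v)$, which is an
in-step of both $v$ and $y$.

Restricting to $G_0$, we obtain a total colouring that satisfies (i). In the rest
of the proof, palettes are taken in $G_0$. Initially no palette contains a colour
reserved at its vertex, and each step adds at most one old colour. The only other
change to a palette occurs at the vertex $w$ of a switch when $wx$ is dummy. Then
$w$ is neither big nor paired, and it gains the colour $\beta$, which is not
reserved at $w$. (If $x'=z$ and one of $x,z$ is real, then (H1) shows that the
whole cycle $vwxz$ is real. So the palette of $x$ does not change in this case.)
This proves (iii).

Let $v$ be big. Its out-step adds $\sigma(v)$ to its palette. If $v$ is an end of
the link of a gadget, this step also exchanges the colour of the link for a colour
of $M(v)$; otherwise it changes no old colour. Its in-step replaces one old colour
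$a$ with $\bar\sigma(v)$, where $(v,a,\tin)$ is granted. So there are two
possibilities. Either the palette contains both new colours, and its set of missing
old colours is $X\cup\{a\}$ with $X\in\cB(v)$, $a\notin X$ and $(v,a,\tin)$
granted. Or $v\in A$, the palette contains one new colour, and its set of missing
old colours belongs to $\cB(v)$. By (C1) and (C2), adjacent big vertices have
different palettes.

Finally, suppose that partners $u,v$ have the same palette. If one of them had
taken the spare colour of $uv$, that colour would be absent from the palette of the
other. So this did not happen. By the definitions of the operations, each step of
$u$ or $v$ then adds or removes at most two old colours. For each such colour, the
permit with the vertex and the type of that step is granted. The two steps of one
vertex change different colours, since they touch different edges and only the
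out-step can involve a colour that was initially missing in $H$.

By the first part of (C3), no old colour is changed at both $u$ and $v$. Hence the
changed colours are exactly those of $D$, and $|D|\leq8$. By the second part of
(C3), at most one step changes any old colour. We may assume that it is not a step
of $v$.

An out-step enlarges the palette by one, while an in-step preserves its size. So
$\sigma(v)$ is the only new colour in the palette of $v$. If the out-step of $u$
changes no old colour, then $\sigma(u)$ lies in the palette of $u$. Otherwise no
in-step of $u$ changes an old colour, so $\bar\sigma(u)$ does not lie in the
palette of $u$. Since $\sigma(v)=\bar\sigma(u)$, both cases contradict the equality
of the palettes. This proves (ii).
\end{proof}

\subsection{The algorithm succeeds with positive probability}

It remains to prove Lemma~\ref{lem:algorithm}. We begin with a concentration bound
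for a single round in which (I1)--(I4) hold.

A \emph{basic event} has the form `some move of $\cM$ is performed', where $\cM$
has total weight at most $1$, and its moves all contain a common vertex or all
assign a common colour to a vertex. That vertex or colour is the \emph{label} of
the event. The death of an item is also a basic event, with $\cM$ the set of moves
hitting it. Its label is the corresponding vertex for a vertex or a slot, and the
colour for an arc. A \emph{count of order $i$}, where $i\leq3$, is a sum of at most
$K\Delta^i$ indicators, each a function of at most ten basic events, such that no
label occurs in more than $K\Delta^{i-1}$ of the indicators.

\begin{lemma}\label{lem:concentration}
A count $Z$ of order $i$ is very likely within $\Delta^{i-1/3}$ of its expectation.
\end{lemma}

\begin{proof}
The count is a function of $\Delta^{O(1)}$ independent activations and coins. Let
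$Z_n$ be its value after resampling the $n$-th variable, and let
$V:=\sum_n\E'(Z-Z_n)^2$, where $\E'$ averages only over the resampling. The moment
inequality of Boucheron, Bousquet, Lugosi and Massart~\cite[Theorem~2]{BBLM05}
gives
\[
\|Z-\E Z\|_\kappa\leq4\sqrt\kappa\,\bigl\|\sqrt V\bigr\|_\kappa
\qquad\text{for all }\kappa\geq2 .
\]

Call a move \emph{relevant} if it belongs to one of the sets $\cM$ involved in $Z$,
or clashes with a member of one. With probability at least $1-e^{-\log^3\Delta}$,
each of these sets has at most $\log^3\Delta$ active members, and each relevant
move clashes with at most $\log^3\Delta$ active moves. Suppose that this is so.

Changing one activation can affect a basic event only if its set $\cM$ contains
that move or an active move clashing with it. These moves account for at most $K$
labels. A coin affects a single label. Thus $|Z-Z_n|\leq K\Delta^{i-1}$ for all
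$n$. A given indicator can be changed only by its coins, by the moves in its sets
$\cM$, and by the moves clashing with their active members. At most $K$ of these
moves are active, and their total weight is at most $K$. Hence
$\sum_n\E'|Z-Z_n|\leq K\Delta^i$, and so $V\leq K\Delta^{2i-1}$.

In every case $V\leq\Delta^{O(1)}$. With $\kappa=\log\Delta$ we get
$\|Z-\E Z\|_\kappa\leq K\Delta^{i-1/2}$, and Markov's inequality applied to
$|Z-\E Z|^\kappa$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:algorithm}]
We follow $\Delta^{O(1)}$ counts per vertex, each determined within a bounded
distance of that vertex. In every round we use the Local Lemma to choose an outcome
in which all of them satisfy the bound of Lemma~\ref{lem:concentration}. Put
$\delta:=\Delta^{-0.19}$. Then $Kr^2+\Delta^{-1/3}=o(\delta)$ in every round, and
$T\delta=o(\eps p^2\eta^2)$.

\smallskip\noindent\textbf{Surviving items.}
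Consider a tuple of at most ten distinct living items. The probability that all of
them survive a round is at least the product of their survival probabilities, minus
$O(r^2)$. For a single item, or a pair of items counted in (I1), (I2) or (I3), it is
also at most this product plus $o(\delta)$. Indeed, no move hits both items of a
pair in (I1) or (I2). For a pair in (I3), the moves hitting both have total weight
at most $\omega+Kr/\Delta=o(\delta)$, by~\eqref{eq:gadgets}.

We count the surviving tuples in the following families:
\begin{itemize}
\item the pairs of items in (I1), (I2) and (I3);
\item for each $w$, the gadgets in (S2), each represented by its four tails, its
four arcs and the slot of its second head;
\item for each sparse vertex, the triples in (S4), each represented by its two arcs
together with their tails and the slots of their heads;
\item the vertices, and the slots outside $R$, of each set in $\cY$; the vertices
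of each $N_0(v)$; and the vertices $v$ of the pairs $(v,a)$ in each $Q\in\cQ$.
\end{itemize}
These are counts of order at most $3$, where for gadgets we use~\eqref{eq:gadgets}.
Consider one of order $i$. After $j$ rounds it is at least its initial value,
multiplied by $q_j$ for each vertex or arc and by $s_j/s_0$ for each slot, minus
$j\delta\Delta^i$. For the first and last families the corresponding upper bound
holds too. With (S1) and (S2), this proves (I1)--(I4) by induction. The final value
of $q=s$ is $(1+o(1))\eta$, so (A2) follows as well.

Call a vertex \emph{wasted} if it dies without being coloured. Call the slot of a
vertex outside $A$ wasted if it dies in a round without the in-step being taken. By
our bounds on total weights, each of these events has probability at most
$4\eps r+O(r^2)$ in a round. As $\sum_jr_j\leq\log\Delta$, we can ensure that there
are $O(\eps\Delta\log\Delta)$ wasted items in each set of $\cY$, and
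$O(\eps\Delta^2\log\Delta)$ pairs with a wasted vertex in each $Q\in\cQ$. Since
$\eps\log\Delta=o(p^{110}\eta)$, this gives (A1) and the first part of (A4).

\smallskip\noindent\textbf{Sparse vertices.}
Let $v$ be sparse and $j<T/2$, so that
$r/(p^2\Delta)\leq\omega\leq8r/(p^2\Delta)$. By the above, at least
$\zeta p^6\Delta^3$ triples $(u,u',a)$ from (S4) still have both arcs usable. Call a
usable arc \emph{repeating} if its tail lies in $N_0(v)$ and its colour already
appears on a vertex of $N_0(v)$. Let $F_j$ be the number of repeating arcs at the
start of round $j$. It is a count of order $2$.

A repeating arc remains so with probability at least $1-4r$. For all but at most
$\Delta F_j$ of our triples, the arc at $u'$ is not yet repeating. Consider such a
triple. With probability at least $\omega/2$, the arc at $u$ is performed, no other
move giving $a$ to a vertex of $N_0(v)$ is active, and the arc at $u'$ stays
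usable. Here we use that the arc at $u$ hits neither $u'$, nor the arc at $u'$, nor
the slot of its head. For fixed $(u',a)$ these events are disjoint. Therefore
\[
\E F_{j+1}\geq(1-4r)F_j+\frac\omega2\bigl(\zeta p^6\Delta^3-\Delta F_j\bigr)
\geq\Bigl(1-\frac{5r}{p^2}\Bigr)F_j+\frac{r\zeta p^4\Delta^2}2 .
\]
By induction we can ensure that $F_j\geq\zeta p^7\Delta^2j/T$ for $j\leq T/2$.

The number of vertices coloured in round $j$ by performing a repeating arc is a
count of order $1$, with expectation at least $\omega F_j/2$. Summing over $j<T/2$,
we obtain $\Omega(\zeta p^5\Delta)$ such vertices. This proves (A3).

\smallskip\noindent\textbf{Dense vertices.}
Fix $Q\in\cQ$. Call $(v,a)\in Q$ \emph{free} if $v$ is dense and no vertex of
$N_0(v)$ has colour $a$. For a free pair, let $n=n(v,a)$ be the number of open arcs
of colour $a$ with tail in $N_0(v)$, and let $b=b(v,a)$ be the number of dead arcs
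among them. At the start of round $j$ put
\[
X_j:=\frac{|\{(v,a)\text{ free}: v\text{ is alive}\}|}{2\Delta^2},\qquad
Y_j:=\frac1{2\Delta^2}\sum_{(v,a)\text{ free}}\frac{b(v,a)}{dq_js_j}.
\]
Up to scaling, these are counts of orders $2$ and $3$. We claim that, as long as
$q_j\geq\xi$,
\begin{equation}\label{eq:XY}
Y_j\leq\sqrt\zeta\,(q_j^{-2}-1)\qquad\text{and}\qquad
X_j\leq q_j^{3/2}+\sqrt\zeta\,q_j^{-2}.
\end{equation}
This is true for $j=0$. Consider a round with $q\geq\xi$, so that $s\geq\xi$ too,
and fix a free pair $(v,a)$. Since $|N^+(v)\setminus N_0(v)|\leq2\zeta\Delta$,
invariant (I3) gives $n\leq(1+\eps)dqs$ and
\begin{equation}\label{eq:errors}
0\leq r-\omega n\leq2\eps r+2\omega\zeta\Delta=o(r\sqrt\zeta).
\end{equation}
We also have $\omega\zeta\Delta^2/(dqs)=O(r\zeta p^{-4}\xi^{-4})=o(r\sqrt\zeta)$
and $\delta=o(r\sqrt\zeta)$.

The moves giving $a$ to a vertex of $N_0(v)$ have total weight $\omega(n-b)$. For
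each of the $n-b$ usable arcs $e$ of colour $a$ with tail in $N_0(v)$, let $g_e$ be
the total weight of those among these moves that do not hit $e$. Such a move either
gives $a$ to a vertex of $N_0(v)$ that is distinct from and non-adjacent to the
tail of $e$, or hits that tail, or hits the slot of the head of $e$. As $v$ is
dense and a move hits at most six vertices and slots,
\[
\sum_eg_e\leq2\omega\zeta\Delta^2+6r .
\]
The arc $e$ dies with probability $r$. With probability at least
$\omega(n-b)-g_e-O(r^2)$, it is hit by a performed move that gives $a$ to a vertex
of $N_0(v)$. So the probability that $e$ dies while $(v,a)$ stays free is at most
$r-\omega(n-b)+g_e+O(r^2)$. By~\eqref{eq:errors}, these bounds sum over $e$ to at
most $(1+\eps)rb+dqs\cdot o(r\sqrt\zeta)$. Each of the $b$ arcs that are already
dead stays open with probability at most $(1-r)(1-r')+\delta$. Dividing by
$dq_{j+1}s_{j+1}=dqs(1-r)(1-r')$ and summing over the free pairs, we get
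\[
\E Y_{j+1}\leq(1+1.1r)Y_j+o(r\sqrt\zeta).
\]

If $v$ is alive, it dies with probability $r$. Each of the $n-b$ usable arcs has
weight at least $0.9\omega$ and does not hit $v$. So the probability that $v$ stays
alive and $(v,a)$ stays free is at most
\[
1-r-0.9\omega(n-b)+O(r^2)\leq1-1.5r+\omega b .
\]
Hence $\E X_{j+1}\leq(1-1.5r)X_j+rY_j$. Allowing for the deviations in
Lemma~\ref{lem:concentration}, we obtain
\[
Y_{j+1}\leq(1+1.1r)Y_j+r\sqrt\zeta,\qquad
X_{j+1}\leq(1-1.5r)X_j+rY_j+r\sqrt\zeta .
\]
Since $q_{j+1}=(1-r)q_j$, these inequalities give~\eqref{eq:XY} for $j+1$.

For the last $j$ with $q_j\geq\xi$, inequality~\eqref{eq:XY} gives
$X_j\leq2p^{110}q_j$. In later rounds $\E X_{j+1}\leq(1-r)X_j$, because $v$
survives with probability $1-r$. So the final value of $X$ is at most
$3p^{110}\eta$. Every uncoloured vertex is alive or wasted, and the second part of
(A4) follows.
\end{proof}

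\section{Small vertices}\label{sec:small}

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:big} and the next lemma.

\begin{lemma}\label{lem:small}
If $G_0$ has a total colouring as in Lemma~\ref{lem:big}, then $G$ has an
AVD-total colouring with the same $\Delta+3$ colours.
\end{lemma}

\begin{proof}
First consider in turn each edge $uv\in J$ that meets no other edge of $J$ and has
$d_G(u)<\Delta/3$. As in~\cite{CJ12}, we recolour the vertex $u$. We avoid the
colours of its edges and of its neighbours in $G$, the colours reserved at $u$, and
the one colour, if any, that would give $u$ and $v$ the same palette. This excludes
fewer than $\Delta$ colours and changes no other palette. Now the endpoints of every
isolated edge of $J$ have different palettes.

For each $e\in J$, at least $k-4$ of its reserved colours lie in the palette of
neither endpoint. Give $e$ one of these, independently and uniformly at random.
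Adjacent edges of $J$ have disjoint sets of reserved colours, so the result is a
total colouring of $G$. Adjacent big vertices are still distinguished, and so are
the endpoints of isolated edges of $J$.

Let $uv$ be any other edge whose endpoints have equal degree. Both endpoints are
small, and we call the event that their palettes are equal \emph{bad}. We use the
observation from~\cite{JL20} that such an equality determines the random choices.
Once the palette of $v$ is known, each edge of $J\setminus\{uv\}$ at $u$ has at most
one choice compatible with equality.

If $u$ or $v$ meets $m$ edges of $J$, the bad event therefore has probability at
most $(k-4)^{1-m}$. Otherwise $uv\in J$, by the maximality of $J$. It is not
isolated in $J$, so the bad event has probability at most $1/(k-4)$.

A bad event depends on at most $2m$ edges of $J$. Each edge of $J$ affects at most
$2\Delta$ events of the first kind and at most $2m$ of the second. Since
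\[
2m\Bigl(\frac{2\Delta}{(k-4)^{m-1}}+\frac{2m}{k-4}\Bigr)\leq\frac14,
\]
the Local Lemma provides a choice in which no bad event occurs.
\end{proof}

\end{document}
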